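\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\bad}{\mathcal{B}}

\begin{document}

\title{Quasiflats in finite dimensional $\cat(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional $\cat(0)$ space which is either proper and
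cocompact, or piecewise Euclidean with finitely many shapes. We prove that each
$n$-quasiflat in $X$ is at finite Hausdorff distance from a finite union of flat
sectors, and from a set which is locally flat away from a neighborhood of
finitely many sectors of codimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

Proofs of quasi-isometric rigidity in higher rank often begin with a description
of the quasiflats of top dimension. In symmetric spaces and Euclidean buildings
these lie near finite unions of Weyl cones \cite{KL97,EF97}. Bestvina, Kleiner
and Sageev \cite{BKS16} proved that in a proper, cocompact, piecewise Euclidean
$\cat(0)$ $2$-complex they lie near sets which are locally flat outside a compact
set. Huang \cite{Hua17} proved that in an $n$-dimensional $\cat(0)$ cube complex,
$n$-quasiflats lie near finite unions of orthants. Here we obtain both kinds of
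conclusion in every dimension, and for cocompact spaces we need no cell structure.

A {\em flat polyhedron} in $X$ is an isometrically embedded copy of a convex
Euclidean polyhedron, that is, of a nonempty finite intersection of closed
half-spaces. It is a {\em $k$-sector} if the polyhedron is the cone spanned by $k$
linearly independent vectors. A $0$-sector is a point.

\begin{theorem}\label{main}
Let $X$ be a $\cat(0)$ space of dimension $n\geq 2$, and assume that either
\begin{itemize}
\item[(a)] $X$ is proper and its isometry group is cocompact, or
\item[(b)] $X$ is a piecewise Euclidean complex, not necessarily locally finite,
with finitely many isometry types of cells.
\end{itemize}
Then every $n$-dimensional $(L,A)$-quasiflat $Q\subset X$ is at Hausdorff
distance at most $D(n,L,A)$ from a closed set $S$ with the following properties.

1. There are finitely many $n$-sectors in $S$ whose union is at finite Hausdorff
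distance from $S$, and hence from $Q$.

2. $S$ is locally isometric to $\R^n$ outside a bounded neighborhood of a finite
union of sectors of dimension at most $n-2$.

3. In case (b), and in case (a) if $X$ is a locally finite piecewise Euclidean
complex, $S$ is a subcomplex and is equal to a finite union of flat polyhedra.
\end{theorem}

For $n=2$, part 2 in case (a) is the main theorem of \cite{BKS16} with the
polyhedral hypothesis removed. For $n\geq 3$, part 1 was known for cube complexes
and buildings, but to our knowledge not for general polyhedral complexes. The
closest results for general $\cat(0)$ spaces are due to Kleiner--Lang
\cite{KL20} and Huang--Kleiner--Stadler \cite{HKS}, who show that $Q$ is
sublinearly close to the geodesic cone over its limit set. Under our hypotheses,
part 1 improves this to finite Hausdorff distance, and shows that the limit set
is a finite union of round spherical simplices.

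As in \cite{BKS16}, we take $S$ to be the support of the homology class carried
by $Q$. The proof then rests on two observations. The first is that $S$ has only
finitely many local shapes even when $X$ has no cells, because nearby top
dimensional cycles are locally equal. It follows that far from a base point, $S$
is locally an exact product with a line, in a nearly radial direction. The second
is that these local products fit together to an exact product on a conical
neighborhood of each point at infinity (Proposition \ref{propsplit}). This allows
an induction on the dimension of the Euclidean factor.

\bigskip
{\bf Remarks.}
\begin{enumerate}
\item Support sets and their geodesic extension property come from
\cite{KL97,Xie05,BKS16}, and were adapted to $\cat(0)$ spaces of finite dimension
in the appendix of \cite{Hua17}. Xie \cite{Xie05} used them to find flat sectors in
piecewise Riemannian $2$-complexes. Lemma \ref{lemlines} is a variant of
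\cite[Lemma 3.13]{BKS16}. Sorting points by the number of directions in which a
ball splits is an idea from regularity theory; compare \cite{CN13}.

\item Some finiteness assumption is needed. If $\phi''>0$ for $r>0$ and
$\phi'\leq 2$, then the plane with metric $dr^2+\phi(r)^2d\theta^2$ is
bilipschitz to $\R^2$ but contains no $2$-sector.

\item One would like to prove part 1 assuming only that $X$ has asymptotic rank
$n$, rather than dimension $n$. Such results are known for symmetric spaces
\cite{KL97,EF97} and in cubical and coarse median settings
\cite{BHS21,Bow19,HKS}. We have not been able to prove or disprove this in general.
Nor do we obtain a uniform bound on the number of sectors.
\end{enumerate}

\tableofcontents

\section{Preliminaries}

\subsection{$\cat(0)$ spaces}
Our general reference is \cite{BH99}. Throughout, $X$ is a complete $\cat(0)$
space, geodesics have unit speed, and $B(x,r)$ is an open ball. Subsets carry the
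restricted metric, not the path metric. For $x\in S\subset X$ we write
$B_S(x,r)=B(x,r)\cap S$. We use the convexity of the distance function freely,
together with two facts.
\begin{itemize}
\item Local geodesics in $X$ are geodesics. More generally, a locally isometric
embedding of a complete connected length space into $X$ is an isometric embedding
\cite[II.4.14]{BH99}.
\item The union of the lines parallel to a given line is closed, convex, and
isometric to a product $\R\times Y$ whose $\R$-fibers are these lines
\cite[II.2.14]{BH99}.
\end{itemize}

Given a ray $\ga$, let $\Phi_t:X\ra X$ be the $1$-Lipschitz map which moves each
point a distance $t$ along the ray from that point asymptotic to $\ga$. A {\em
conical neighborhood} of $\ga$ is a set
$$
U_\ga(\eps,a)=\bigcup_{t\geq a}B(\ga(t),\eps t),\qquad 0<\eps<1,\quad a>0.
$$
It is convex, and each $\Phi_t$ maps it into itself. It contains a conical
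neighborhood of any given ray asymptotic to $\ga$.

We say that $S\subset X$ {\em splits off $\R^k$} if $X$ has a closed convex subset
$\R^k\times Y$ in which $S$ takes the form $\R^k\times S'$.

\begin{lemma}\label{lemproj}
If $P\subset\R^k\times Y$ is a flat polyhedron, then so is its projection $P'$ to
$Y$, and hence so is $\R^k\times P'$.
\end{lemma}
\proof
Identify $P$ with a Euclidean polyhedron. The components of a geodesic in a product
are constant speed geodesics, so the projection $\alpha:P\ra\R^k$ is affine. The
squared distance between the images of $v,w\in P$ in $Y$ is
$|v-w|^2-|\alpha(v)-\alpha(w)|^2$, a positive semidefinite quadratic form in $v-w$.
Dividing by its kernel identifies $P'$ with a linear image of $P$.
\qed

\medskip
A Euclidean polyhedron is the sum of a polytope and a finitely generated cone.
Therefore a flat polyhedron is at finite Hausdorff distance from a finite union of
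sectors contained in it.

\subsection{Linear functions on balls}
We need a local version of the Euclidean factor of a $\cat(0)$ space. The following
formalism is related to the quasilinearization of Berg and Nikolaev \cite{BN08}.

Let $S$ be a proper metric space and $B=B_S(x,r)$. Functions on $B$ will be taken
modulo additive constants. For $y,y'\in B$ and $u:B\ra\R$, we write $y'=y+u$ if
$$
z\mapsto d(y',z)^2-d(y,z)^2+2u(z)
$$
is constant on $B$. The points $y,y'$ determine $u$. Also $y$ and $u$ determine
$y'$: if $d(y',\cdot)^2-d(y'',\cdot)^2$ is constant, evaluating at $y'$ and $y''$
gives $y'=y''$. Clearly $(y+u)+w=y+(u+w)$ whenever the left side is defined, and
$(y+u)+(-u)=y$.

We call $u$ {\em linear} if each point of $B$ has a neighborhood $V$ and a $t_0>0$
such that $y+tu$ is defined for all $y\in V$ and $|t|<t_0$. Let $E(x,r)$ be the set
of linear functions on $B$; it depends only on the metric space $B$. For example,
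if $S=\R\times S'$, then the first coordinate is linear on every ball, and the maps
$y\mapsto y+tu$ are the usual translations.

\begin{lemma}\label{lemlinear}
1. $E(x,r)$ is an inner product space. For $u,w\in E(x,r)$,
$$
d(y+u,z+u)=d(y,z)\quad\mbox{and}\quad d(y+u,y+w)=|u-w|
$$
whenever these points are defined.

2. The point $y+u$ is defined whenever $|u|<r-d(x,y)$.

3. Restriction to a ball $B_S(x',r')\subset B$ is a linear isometric embedding
$E(x,r)\ra E(x',r')$, compatible with translations.

4. If $2|u|+r'\leq r$, then $y\mapsto y+u$ is an isometry from $B_S(x,r')$ onto
$B_S(x+u,r')$.
\end{lemma}
\proof
Suppose $y'=y+u$ and $z'=z+w$. Evaluating the defining identities gives
\begin{align*}
2\big(u(z')-u(z)\big)&=d(y',z)^2+d(y,z')^2-d(y,z)^2-d(y',z')^2\\
&=2\big(w(y')-w(y)\big).
\end{align*}
In particular $d(y,y')^2=u(y')-u(y)$. Now let $u,w$ be linear, and apply the
displayed equation to $tu$ and $sw$. It shows that there is a number
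$\langle u,w\rangle$ such that
$$
w(y+tu)-w(y)=t\langle u,w\rangle,\qquad u(z+sw)-u(z)=s\langle u,w\rangle
$$
whenever these points are defined. Thus $d(y,y+tu)^2=t^2\langle u,u\rangle$. It
follows that $(y+tu)+tw$ is defined for small $t$, locally uniformly in $y$, so
$u+w$ is linear. The pairing is symmetric and bilinear. If $\langle u,u\rangle=0$,
then $y+tu=y$, so $u$ is constant. The defining identity now reads
$$
d(y+u,z)^2=d(y,z)^2+2\big(u(y)-u(z)\big)+|u|^2 .
$$
Applying this twice gives the first formula in 1. The second holds because
$y+w=(y+u)+(w-u)$.

For 2, note that the points $y+tu$ with $0\leq t\leq 1$ stay in a fixed compact
subset of $B$ as long as they are defined, and on this subset one can translate by
steps of a uniform size. Assertion 3 is immediate, and 4 follows from 1 and 2
applied to $u$ and $-u$.
\qed

\subsection{Support sets}\label{secsupport}
Dimension means geometric dimension in the sense of Kleiner \cite{Kle99}. For proper
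spaces it agrees with topological dimension, and for polyhedral complexes with the
largest dimension of a cell. We use only the following consequence of
\cite[Theorem A]{Kle99}: if $\dim X=n$, then $H_{n+1}(U,V)=0$ for all open sets
$V\subset U\subset X$. Homology is singular, with integer coefficients.

Suppose $\dim X=n$, and let $f:\R^n\ra X$ be a continuous quasi-isometric embedding.
Its image $Q$ is closed and proper. If $K\subset X$ is closed and $K\cap Q$ is
compact, then $f^{-1}(K)$ is compact, and the orientation class of $\R^n$ pushes
forward to a class
$$
\si_K\in H_n(X,X\setminus K).
$$
These classes are compatible with restriction to smaller $K$. The {\em support set}
of $f$ is $S=\{x\in X\mid \si_{\{x\}}\neq 0\}\subset Q$. Singular chains have compact
carriers, so if $x\notin S$ then $\si_K=0$ for some closed ball $K$ centered at $x$.
In particular $S$ is closed.

\begin{lemma}\label{lemvanish}
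If $K$ is closed, $K\cap Q$ is compact, and $K\cap S=\emptyset$, then $\si_K=0$.
\end{lemma}
\proof
Since $H_{n+1}(X,X\setminus(K_1\cap K_2))=0$, the Mayer--Vietoris sequence shows that
$\si_{K_1}=0$ and $\si_{K_2}=0$ imply $\si_{K_1\cup K_2}=0$. Cover $K\cap Q$ by the
interiors of finitely many closed balls on which $\si$ vanishes. The part of $K$
outside these interiors is closed and misses $Q$, so $\si$ vanishes there too.
\qed

\section{Tame sets}

This section is purely metric: $X$ is any complete $\cat(0)$ space. We isolate three
properties of support sets and show that they force a polyhedral structure at large
scale.

\begin{definition}
A nonempty closed subset $S\subset X$ is {\em tame} if the following hold.
\begin{itemize}
\item[(T1)] For $p\in X$ and $x\in S\setminus\{p\}$, the segment $\ol{px}$ extends to
a ray whose part beyond $x$ lies in $S$.
\item[(T2)] There is an integer $N$ such that no ball $B_S(x,r)$ contains more than
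$N$ points at mutual distances greater than $r/2$.
\item[(T3)] For each $r$ there is a finite list of compact metric spaces such that
every ball $B_S(x,r)$ lies in a subset of $S$ isometric to a member of the list.
\end{itemize}
We call $S$ {\em locally polyhedral} if each of its points has a neighborhood in $S$
which is covered by finitely many flat polyhedra contained in $S$.
\end{definition}

By (T2), a tame set is doubling and proper. Any Euclidean ball isometrically embedded
in it has dimension at most $N$, so $\dim E(x,r)\leq N$ for all $x$ and $r$.

Fix an integer $n$, and let $\sing(S)$ be the closed set of points at which $S$ is not
locally isometric to $\R^n$. To treat two cases at once, let $S^*$ denote either $S$
or $\sing(S)$, with the same choice for all tame sets.

\begin{theorem}\label{thmtame}
If $S$ is tame, then there are finitely many flat polyhedra in $S^*$ whose union is at
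finite Hausdorff distance from $S^*$. If $S$ is also locally polyhedral, then $S$ is a
finite union of flat polyhedra.
\end{theorem}

When $S^*$ is empty we take the empty union. For the rest of the section, $S$ is tame.

\subsection{Limits of tame sets}
Fix a nonprincipal ultrafilter $\om$. Given a sequence $x_j\in S$, let $(X_\om,x_\om)$
be the ultralimit of the pointed spaces $(X,x_j)$, without rescaling. It is a complete
$\cat(0)$ space. Let $S_\om\subset X_\om$ be the closed subset of points represented by
sequences in $S$.

\begin{lemma}\label{lemlimit}
Given $r>0$, for $\om$-almost every $j$ there is an isometry
$$
\iota_j:B_S(x_j,r)\ra B_{S_\om}(\iota_j(x_j),r)
$$
such that, for any $y_j\in B_S(x_j,r)$, the points $\iota_j(y_j)$ converge along $\om$
to the point represented by $(y_j)$. The set $S_\om$ is tame with the same constant
$N$, and is locally polyhedral if $S$ is. If $x_j\in\sing(S)$ for all $j$, then
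$x_\om\in\sing(S_\om)$.
\end{lemma}
\proof
By (T3) there is a single compact space $K$ and, for almost every $j$, an isometric
embedding $\psi_j:K\ra S$ whose image contains $B_S(x_j,r+1)$. Let $\psi:K\ra S_\om$ be
the ultralimit of the $\psi_j$. Since $K$ is compact, $\psi(K)$ contains
$B_{S_\om}(x_\om,r+1)$. The maps $\iota_j=\psi\circ\psi_j^{-1}$ have the required
properties.

Any point of $S_\om$ can serve as the base point, so this also proves (T3) for $S_\om$,
and shows that $S_\om$ is locally isometric to $S$. Polyhedra covering a neighborhood of
a point can be cut down to arbitrarily small ones, so $S_\om$ is locally polyhedral if
$S$ is. Properties (T1) and (T2) pass directly to ultralimits. Finally, if
$x_j\in\sing(S)$, then the points $\iota_j(x_j)$ lie in the closed set $\sing(S_\om)$
and converge to $x_\om$.
\qed

\medskip
Fix $p\in X$. For rays $\ga,\ga'$ issuing from $p$, the quotient $d(\ga(t),\ga'(t))/t$
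is nondecreasing in $t$. Its limit $d_T(\ga,\ga')$ defines a complete metric on the set
of these rays. Let $Z$ be the closure, in this metric, of the set of rays which
eventually lie in $S$. By (T1), each point of $S\setminus\{p\}$ lies on a ray in $Z$.

Finitely many rays which are eventually in $S$ and have mutual distances greater than
$\delta$ give, for large $t$, a $\delta t$-separated subset of $S$ of diameter at most
$2t$. By (T2) their number is bounded in terms of $\delta$ and $N$. Hence $Z$ is
compact, and by Dini's theorem
\begin{equation}\label{eqdini}
\frac{d(\ga(t),\ga'(t))}{t}\longrightarrow d_T(\ga,\ga')
\quad\mbox{uniformly on } Z\times Z .
\end{equation}

\begin{lemma}\label{lemlines}
Suppose $t_j=d(p,x_j)\ra\infty$. Let $\ga_j\in Z$ pass through $x_j$, and let
$\ell\subset X_\om$ be the line for which $\ell(s)$ is represented by
$(\ga_j(t_j+s))$. Then $S_\om$ is a union of lines parallel to $\ell$.
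\end{lemma}
\proof
Let $y\in S_\om$ be represented by points $y_j\in S$, and let $\ga_j'\in Z$ pass
through $y_j$. The distances $d(\ga_j(t_j),\ga'_j(t_j))$ are bounded, so
$d_T(\ga_j,\ga_j')\ra 0$ by \eqref{eqdini}. The convex function
$t\mapsto d(\ga_j(t),\ga'_j(t))$ has slopes between $0$ and $d_T(\ga_j,\ga_j')$.
Therefore the $\ga_j'$ converge to a line through $y$ parallel to $\ell$.

Thus $S_\om$ lies in the parallel set $\R\times Y$ of $\ell$. Apply (T1) for $S_\om$
to a segment which arrives at $y$ along its $\R$-fiber. The extension lies in
$\R\times Y$, so it stays in that fiber. Doing this from both sides shows that the
whole fiber lies in $S_\om$.
\qed

\medskip
If $d(p,x)>1$, let $x^-$ be the point of $\ol{px}$ at distance $1$ from $x$.

\begin{corollary}\label{corradial}
Let $r\geq 2$ and $\eta>0$. For every $x\in S$ sufficiently far from $p$, there is a
unit vector $u\in E(x,r)$ with $d(x+u,x^-)<\eta$.
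\end{corollary}
\proof
Suppose this fails along a sequence $x_j$ tending to infinity. By Lemma \ref{lemlines}
we have $S_\om=\R\times S'$, with $\ell$ an $\R$-fiber. Pulling back minus the first
coordinate by $\iota_j$ gives a unit vector $u_j\in E(x_j,r)$. By Lemma \ref{lemlimit},
the sequences $(x_j+u_j)$ and $(x_j^-)$ both represent $\ell(-1)$. This is a
contradiction.
\qed

\subsection{Asymptotic splitting}
In this subsection we fix a ray $\ga$ in $X$, with its maps $\Phi_t$, and take
$p=\ga(0)$.

\begin{definition}
Let $r\geq 2$. A geodesic $\rho:I\ra S$ is {\em $r$-straight} if for each $t\in I$
there is a unit vector $u_t\in E(\rho(t),r)$ such that $\rho(t+s)=\rho(t)+su_t$
whenever $|s|\leq 1$ and $t+s\in I$. A point $x\in S$ is {\em $r$-good} if the ray
$t\mapsto\Phi_t(x)$ lies in $S$ and is $r$-straight.
\end{definition}

\begin{lemma}\label{lemtransport}
Suppose $x$ is $r$-good. Then $\Phi_t$ maps $B_S(x,r)$ isometrically onto
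$B_S(\Phi_t(x),r)$ for all $t\geq 0$. If $y\in S$, $r'\geq 2$ and
$d(x,y)\leq r-r'$, then $y$ is $r'$-good.
\end{lemma}
\proof
Put $\rho(t)=\Phi_t(x)$ and $B_t=B_S(\rho(t),r)$. If $0<|t-t'|\leq 1$, then $u_t$ and
$u_{t'}$ agree up to a constant on $B_t\cap B_{t'}$, because both are determined there
by the pair of points $\rho(t),\rho(t')$. So they define the same small translations on
the overlap.

Let $y\in B_0$ and $c=d(x,y)$. Move $y$ by these translations, in steps shorter than
$\min(1,r-c)$. By Lemma \ref{lemlinear}, each step preserves the distance to the
corresponding point of $\rho$, so the process continues forever. It produces a path
$\rho_y$ in $S$ with $d(\rho_y(t),\rho(t))=c$ and
$$
\rho_y(t+s)=\rho_y(t)+su_t\qquad\mbox{for } |s|\leq 1,\ |s|<r-c,\ t+s\geq 0.
$$
This path is a local geodesic, hence a ray asymptotic to $\rho$, so
$\rho_y(t)=\Phi_t(y)$. The steps preserve distances and can be reversed, which proves
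the first assertion. For the second, restrict $u_t$ to $B_S(\rho_y(t),r')$.
\qed

\begin{proposition}\label{propsplit}
For every $r\geq 2$ there is a conical neighborhood $U$ of $\ga$ such that every point
of $S\cap U$ is $r$-good.
\end{proposition}

Here is the idea. Consider the points which are not good and have the fewest local
translations. Translating such a point sweeps out a convex set of points which are not
good. This set is nearly radial, so if it comes close to $\ga(\infty)$ then it also
reaches back to a fixed compact set. A limit of such sets contains a good point, and
this is impossible because goodness spreads to nearby points.

\proof
For $-1\leq k\leq N$ put
$$
r_k=r+2(N-k),\qquad T_k=\{x\in S\mid \dim E(x,r_k)\leq k\}.
$$
Then $T_{-1}=\emptyset$, $T_N=S$ and $r_N=r$. We prove by induction on $k$ that in some
conical neighborhood of $\ga$, all points of $T_k$ are $r_k$-good.

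Assume this for $k-1$ with the neighborhood $U=U_\ga(2\eps,a)$, and write
$R=r_{k-1}=r_k+2$. After increasing $a$, we may assume that $\eps a>2$, and that
Corollary \ref{corradial} applies, with radius $R$ and $\eta=\eps/8$, to all points of
$S$ at distance at least $a/2$ from $p$. Comparing dimensions, we see that
\begin{equation}\label{eqstable}
E(x,R)\ra E(x,r_k)\ \mbox{ is an isomorphism for } x\in T_k\setminus T_{k-1},
\end{equation}
and that both spaces then have dimension $k$.

\medskip
{\em Step 1. If $x\in T_k\cap U$ is $r_k$-good, then it is $R$-good.}

Let $\rho(t)=\Phi_t(x)$, and let $u_t\in E(\rho(t),r_k)$ be the vectors given by
straightness. We have $\rho(t)\in U$. By Lemma \ref{lemtransport}, $B_S(\rho(t),r_k)$ is
isometric to $B_S(x,r_k)$, so $\rho(t)\in T_k$. If $\rho(t)\notin T_{k-1}$, then $u_t$
extends to an element of $E(\rho(t),R)$ by \eqref{eqstable}. If $\rho(t)\in T_{k-1}$,
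then $\rho(t)$ is $R$-good by induction, so some element of $E(\rho(t),R)$ translates
$\rho(t)$ to $\rho(t+1)$. This element again extends $u_t$. Hence $\rho$ is
$R$-straight.

\medskip
{\em Step 2. Construction of convex leaves.}

Let $\bad$ be the set of points of $T_k\cap U$ which are not $r_k$-good. It is disjoint
from $T_{k-1}$. Let $C\subset U$ be the closure of $U_\ga(\eps,a)$, and for
$y\in\bad\cap C$ put
$$
\Pi_y=\{y+u\mid u\in E(y,R),\ |u|\leq 1\}\cap C .
$$
This is the intersection of $C$ with an isometrically embedded Euclidean ball, so it is
compact and convex.

We claim that $\Pi_y\subset\bad$. A point $y'=y+u$ of $\Pi_y$ lies in $T_k$ by part 4
of Lemma \ref{lemlinear}. If it were $r_k$-good, it would be $R$-good by Step 1, and
then $y$ would be $r_k$-good by Lemma \ref{lemtransport}. This proves the claim.

By \eqref{eqstable}, both $E(y,R)$ and $E(y',R)$ restrict isomorphically onto the
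$k$-dimensional space $E(y',r_k)$. Consequently
\begin{equation}\label{eqplaque}
\Pi_{y'}=\{y+u+w\mid w\in E(y,R),\ |w|\leq 1\}\cap C .
\end{equation}
In particular the relation $y'\in\Pi_y$ is symmetric. A {\em leaf} is a class of the
equivalence relation on $\bad\cap C$ which it generates.

Give a leaf $\Lambda$ the metric $d_\Lambda$ obtained by taking the infimum of
$\sum_i d(y_i,y_{i+1})$ over chains with $y_{i+1}\in\Pi_{y_i}$. By \eqref{eqplaque}, a
chain of length at most $1$ starting at $y$ stays in $\Pi_y$, and the closed
$d_\Lambda$-ball of radius $1/2$ about $y$ is isometric, via the inclusion, to the
corresponding ball in $\Pi_y$. So $\Lambda$ is a complete connected length space, and
its inclusion in $X$ is locally isometric, hence isometric. Thus $\Lambda$ is closed and
convex in $X$, and $\Pi_y$ is its closed unit ball about $y$. It follows that every
segment in $\Lambda$ is $R$-straight.

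\medskip
{\em Step 3. If a leaf $\Lambda$ satisfies $d(\ga(T),\Lambda)<\eps T/4$ for some
$T\geq a$, then $d(\ga(a),\Lambda)<\eps a/2$.}

The function $h(t)=d(\ga(t),\Lambda)$ is convex. If the assertion fails, then
$h(t)=\eps t/2$ for some $t\in[a,T]$. Let $y\in\Lambda$ be the point nearest to
$\ga(t)$, so that $t/2\leq d(p,y)\leq 2t$. Choose a unit vector $u\in E(y,R)$ with
$d(y+u,y^-)<\eps/8$. Since $\eps t>2$, we have $y+u\in B(\ga(t),\eps t)\subset C$, and
so $y+u\in\Lambda$.

Put $\la=1-1/d(p,y)$. By convexity $d(y^-,\ga(\la t))\leq\la h(t)$, and hence
$h(\la t)\leq\la h(t)+\eps/8$. Therefore
$$
\frac{h(t)-h(\la t)}{t-\la t}\;\geq\;\frac{h(t)}{t}-\frac{\eps}{8}\cdot\frac{d(p,y)}{t}
\;\geq\;\frac{\eps}{4}.
$$
Since $h$ is convex, $h(T)\geq h(t)+\eps(T-t)/4\geq\eps T/4$, contrary to assumption.

\medskip
{\em Step 4. Completion of the induction.}

Suppose the inductive statement fails for $k$. Then there are points $x_j\in T_k$ which
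are not $r_k$-good, and numbers $t_j\geq j$, with $d(x_j,\ga(t_j))<t_j/j$. For large $j$
we have $x_j\in\bad\cap C$. By Step 3, the leaf of $x_j$ contains a point $y_j$ within
$\eps a/2$ of $\ga(a)$. The segments $\rho_j$ from $y_j$ to $x_j$ lie in $S$ and are
$R$-straight. After passing to a subsequence, they converge to a ray $\rho$ in $S$
starting at $y=\lim y_j$. By convexity, $\rho$ is asymptotic to $\ga$.

Fix $t\geq 0$. For large $j$, the unit vector of $E(\rho_j(t),R)$ which translates along
$\rho_j$ restricts to a unit vector of the finite dimensional space $E(\rho(t),r_k+1)$.
Let $u_t$ be a subsequential limit of these vectors. Part 1 of Lemma \ref{lemlinear}
gives $\rho(t+s)=\rho(t)+su_t$ for $|s|\leq 1$, $t+s\geq 0$. So $y$ is $(r_k+1)$-good.
By Lemma \ref{lemtransport}, $y_j$ is then $r_k$-good for large $j$, which contradicts
$y_j\in\bad$.
\qed

\subsection{Flat polyhedra}
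We now transfer flat polyhedra from a limit of $S$ back to $S$.

\begin{lemma}\label{lemlift}
Let $\ga$ be a ray in $S$, and let $M=S_\om$ be the limit with base points
$x_j=\ga(j)$. Let $D\geq 0$, and suppose that $M^*$ lies in the closed $D$-neighborhood
of a finite union of flat polyhedra in $M^*$. Then $\ga$ has a conical neighborhood $U'$
such that $S^*\cap U'$ lies in the closed $D$-neighborhood of a finite union of flat
polyhedra in $S^*$.
\end{lemma}
\proof
Define a $1$-Lipschitz map $\Psi:X\ra X_\om$ by sending $x$ to the point represented by
$(\Phi_j(x))$. By Lemma \ref{lemlines} we may write $M=\R\times M'$, with
$\Psi(\ga(t))=(t,o)$. The set $M^*$ is invariant under the $\R$-translations. So by Lemma
\ref{lemproj} we may assume that the given polyhedra have the form $\R\times C_i$, with
$C_i\subset M'$ a flat polyhedron. Pick $c_i\in C_i$, and fix $r$ larger than $2$, $D$
and all the $d(o,c_i)$. Let $U=U_\ga(\eps,a)$ be given by Proposition \ref{propsplit}.
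We claim that for $x,x'\in S\cap U$:
\begin{itemize}
\item[(i)] $\Psi$ maps $B_S(x,r)$ isometrically onto $B_M(\Psi(x),r)$.
\item[(ii)] If $d(\Psi(x),\Psi(x'))<r$, then $d(x,x')=d(\Psi(x),\Psi(x'))$.
\end{itemize}
Assertion (i) follows from Lemma \ref{lemtransport}, using the properness of $S$ for
surjectivity. In (ii), we have $d(\Phi_j(x),\Phi_j(x'))<r$ for some $j$, so
$\Phi_j(x')=\Phi_j(z)$ for some $z\in B_S(x,r)$. Let $t\geq 0$ be minimal with
$\Phi_t(x')=\Phi_t(z)$. If $t>0$, take $t'$ slightly smaller than $t$. Then
$\Phi_{t-t'}$ fails to be injective on the $r$-ball of $S$ about the $r$-good point
$\Phi_{t'}(x')$, contradicting Lemma \ref{lemtransport}. So $x'=z$, and (ii) follows
from (i).

Let $\|\cdot\|$ be the $\ell^1$-norm in Euclidean coordinates on $C_i$, and consider the
flat polyhedron
$$
P_i=\{(t,z)\in\R\times C_i\mid t\geq\max(a,2r/\eps),\ \|z-c_i\|\leq\eps t/2\}.
$$
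We check that $P_i\subset\Psi(S\cap U)$. Let $(t,z)\in P_i$. By (i), the point $(t,c_i)$
has a preimage in $B_S(\ga(t),r)$. Starting there, use (i) repeatedly to lift the segment
from $(t,c_i)$ to $(t,z)$. The lift stays at distance less than $r+\eps t/2\leq\eps t$
from $\ga(t)$. It therefore remains in $U$, and can be continued to the end.

By (ii), the inverse of $\Psi|_{S\cap U}$ is well defined and locally isometric on $P_i$.
Hence it is an isometric embedding, and its image $\tilde P_i$ is a flat polyhedron. By
(i), a point of $S\cap U$ lies in $S^*$ exactly when its image lies in $M^*$. In
particular $\tilde P_i\subset S^*$.

Finally, let $U'=U_\ga(\eps',a')\subset U$, and take $x\in S^*\cap B(\ga(t),\eps't)$ with
$t\geq a'$. Then $\Psi(x)=(s,w)$ lies in $M^*$, within $\eps't$ of $(t,o)$. Choose $i$ and
$z\in C_i$ with $d(w,z)\leq D$. We have $s\geq(1-\eps')t$ and $d(z,c_i)\leq D+\eps't+r$.
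If $\eps'$ is small enough and $a'$ is large enough, these inequalities force
$(s,z)\in P_i$. Then $d(x,\tilde P_i)\leq D$ by (ii).
\qed

\bigskip
{\em Proof of Theorem \ref{thmtame}.}
Fix the constant $N$. We use downward induction on $k$ to prove the theorem for all tame
sets, in all complete $\cat(0)$ spaces, which split off $\R^k$. For $k>N$ there are no
such sets, and the case $k=0$ is the theorem.

Let $S=\R^k\times S'\subset\R^k\times Y$, and choose $p\in S_0=\{0\}\times S'$. Let
$Z_0\subset Z$ be the compact subset of rays contained in $\{0\}\times Y$. By (T1), each
point of $S_0\setminus\{p\}$ lies on a ray in $Z_0$.

We claim that each $\ga\in Z_0$ has a conical neighborhood $U_\ga$ such that
$S^*\cap U_\ga$ is within bounded distance of finitely many flat polyhedra in $S^*$. If
some conical neighborhood of $\ga$ misses $S$, this is trivial. Otherwise Proposition
\ref{propsplit} provides a ray $\rho\subset S$ asymptotic to $\ga$. Its
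$\R^k$-coordinate is constant, so after translating we may assume $\rho\subset S_0$. The
limit of $S$ with base points $\rho(j)$ has the form
$M=\R^k\times S'_\om\subset\R^k\times Y_\om$. By Lemma \ref{lemlines}, $S'_\om$ is a union
of parallel lines, so $M$ splits off $\R^{k+1}$. By Lemma \ref{lemlimit} the inductive
hypothesis applies to $M$. Lemma \ref{lemlift}, applied to $\rho$, now proves the claim.

If $U_\ga=U_\ga(\eps,a)$ and $d_T(\ga,\ga')<\eps$, then $\ga'(t)\in U_\ga$ for all
$t\geq a$. Since $Z_0$ is compact, finitely many of the sets $U_\ga$ cover $S_0$ outside a
bounded set. Adding one point of $S^*$ to account for this bounded set, we find finitely
many flat polyhedra in $S^*$ with $S^*\cap S_0$ in a bounded neighborhood of their union.
The set $S^*$ is invariant under $\R^k$. Replacing each polyhedron $P$ by the polyhedron
$\R^k\times P'$ of Lemma \ref{lemproj} completes the inductive step for the first
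assertion.

If $S$ is locally polyhedral, so is $M$. We take $S^*=S$ and run the same argument with
$D=0$ in Lemma \ref{lemlift}. The bounded part of $S_0$ is now covered by finitely many
flat polyhedra, by compactness.
\qed

\section{Quasiflats in $n$-dimensional spaces}

In this section $X$ is a complete $\cat(0)$ space of dimension $n\geq 2$, and $Q$ is an
$n$-dimensional $(L,A)$-quasiflat. After moving $Q$ a bounded distance and changing the
constants, in a way which depends only on $n,L,A$, we may assume that $Q$ is the image of
an $L$-Lipschitz $(L,A)$-quasi-isometric embedding $f:\R^n\ra X$
\cite[Lemma 1.2]{LS97}. Let $S$ be the support set of $f$, as in Section
\ref{secsupport}.

The first lemma is essentially contained in \cite{BKS16,Hua17}. We include a proof in the
form we need.

\begin{lemma}\label{lemsupport}
The Hausdorff distance between $S$ and $Q$ is at most $D(n,L,A)$, and $S$ satisfies (T1)
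and (T2).
\end{lemma}
\proof
The map $f$ is bilipschitz on a sufficiently sparse net in $\R^n$. Extending its inverse
gives a Lipschitz map $g:X\ra\R^n$ such that $g\circ f$ moves points at most
$c=c(n,L,A)$. Fix $v\in\R^n$ and put $K=g^{-1}(v)$. Then $K\cap Q$ is compact, and
$g_*\si_K\neq 0$ because $g\circ f$ has degree one. By Lemma \ref{lemvanish}, $K$ contains
a point $f(v')\in S$. Since $|v-v'|\leq c$, we get $d(f(v),S)\leq Lc$. As $S\subset Q$,
the first assertion follows.

To prove (T1), let $x\in S$, $p\neq x$ and $s>0$. Consider the closed sets
$$
W=\{y\in X\mid x\in\ol{py}\},\qquad K=\{y\in W\mid d(x,y)\leq s\},
$$
and let $K_0=\{y\in W\mid d(x,y)=s\}$. Suppose $K_0\cap S=\emptyset$. Then $\si_{K_0}=0$
by Lemma \ref{lemvanish}, so $\si_K$ comes from $H_n(X\setminus K_0,X\setminus K)$. By
excision, this group equals $H_n(B(x,s),B(x,s)\setminus W)$. It follows that $\si_{\{x\}}$
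comes from $H_n(X,X\setminus W)$. But $X\setminus W$ is star-shaped about $p$, so the last
group vanishes. This contradicts $x\in S$.

Hence $\ol{px}$ can be prolonged by length $s$ to another point of $S$. Iterating, we get
a ray which stays within $s$ of $S$ beyond $x$. Since $S$ is proper, we may let $s\ra 0$
and pass to a limit, which proves (T1).

For (T2), take points of $B_S(x,r)$ at mutual distances greater than $r/2$. Use (T1) to
move them away from $x$ along rays, multiplying their distances from $x$ by $\la>1$. By
convexity, the new points lie in $B_S(x,\la r)$ and have mutual distances greater than
$\la r/2$. They belong to $Q$, so for large $\la$ their number is bounded in terms of $n$
and $L$.
\qed

\begin{lemma}\label{lemcocompact}
If $X$ is proper and its isometry group is cocompact, then $S$ satisfies (T3).
\end{lemma}
\proof
Choose a ball $B(o,c)$ whose translates cover $X$. Let $\mathcal F$ be the set of
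$L$-Lipschitz $(L,A)$-quasi-isometric embeddings $h:\R^n\ra X$ with $d(h(0),o)\leq c$. It
is compact in the topology of locally uniform convergence.

Given $r$, let $K$ be the closed ball of radius $c+r$ about $o$. Choose a closed ball
$\Delta\subset\R^n$ such that every $h\in\mathcal F$ sends $\partial\Delta$ and the
exterior of $\Delta$ to points at distance more than $1$ from $K$. If $h,h'\in\mathcal F$
are less than $1$ apart on $\Delta$, then the geodesic homotopy between them is a homotopy
of maps $(\Delta,\partial\Delta)\ra(X,X\setminus K)$. So they define the same class $\si_K$,
and their support sets have the same intersection with $K$. By compactness, only finitely
many subsets of $K$ arise in this way, and each of them is compact.

Now let $x=f(v)\in S$, and choose an isometry $g$ with $gx\in B(o,c)$. The map
$w\mapsto gf(v+w)$ belongs to $\mathcal F$ and has support set $gS$. Thus $B_S(x,r)$ lies
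in $S\cap g^{-1}K$, which is isometric to one of these finitely many sets.
\qed

\begin{theorem}\label{thmqflat}
If $S$ satisfies (T3), then parts 1 and 2 of Theorem \ref{main} hold for $S$.
\end{theorem}
\proof
By Lemma \ref{lemsupport}, $S$ is tame. Theorem \ref{thmtame} gives finitely many sectors
in $S$ whose union is at some finite Hausdorff distance $D'$ from $Q$. They have dimension
at most $n$, since they lie in $Q$.

We show that the sectors of dimension less than $n$ can be discarded. Suppose $q\in Q$ is
at distance at least $R$ from all the $n$-sectors, with $R$ large. Then $Q\cap B(q,R/2)$
lies within $D'$ of the remaining sectors. This set contains at least $c_1R^n$ points at
mutual distances greater than $2D'+1$. The remaining sectors can account for at most
$c_2R^{n-1}$ such points. Here $c_1,c_2>0$ are independent of $q$ and $R$, so $R$ is
bounded. This proves part 1.

By Theorem \ref{thmtame}, $\sing(S)$ is at finite Hausdorff distance from a finite union of
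sectors contained in $\sing(S)$. For part 2 it therefore suffices to show that $\sing(S)$
contains no $(n-1)$-sector. Suppose it contains one, and take a limit of $S$ with base
points going deep into this sector. By Lemma \ref{lemlimit}, we get a tame set whose
singular set contains an $(n-1)$-flat. Next take $n-1$ successive limits, along rays in
mutually orthogonal directions of this flat. By Lemma \ref{lemlines}, each of these splits
off one more line, as in the proof of Theorem \ref{thmtame}. We end with a tame set
$$
M=\R^{n-1}\times M',\qquad \sing(M)\neq\emptyset .
$$
Ultralimits of a quasiflat are quasiflats, so $M$ is quasi-isometric to $\R^n$.

By Theorem \ref{thmtame} and Lemma \ref{lemproj}, $M'$ is at finite Hausdorff distance from
a finite union of sectors in $M'$, necessarily of dimension at most $1$. Let $k$ be the
number of asymptote classes of rays among them. An asymptotic cone of $M$ with fixed base
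point is homeomorphic to the product of $\R^{n-1}$ with the cone over $k$ points. It is also
homeomorphic to $\R^n$, so $k=2$.

By (T1), any two points of $M'$ lie on a line whose ends are eventually in $M'$, and are
therefore asymptotic to these two rays. All such lines are parallel, so two of them which
meet must coincide. Hence $M'$ is contained in a single line, and by (T1) it is the whole
line. Thus $M$ is isometric to $\R^n$, contradicting $\sing(M)\neq\emptyset$.
\qed

\medskip
Together with Lemma \ref{lemcocompact}, this proves parts 1 and 2 of Theorem \ref{main} in
case (a).

\section{Polyhedral complexes}

We keep the notation of the previous section, and assume in addition that $X$ is a piecewise
Euclidean complex which is locally finite or has finitely many isometry types of cells.

\begin{lemma}\label{lemcomplex}
The support set $S$ is a union of closed $n$-cells, and is locally polyhedral. If $X$ has
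finitely many isometry types of cells, then $S$ satisfies (T3).
\end{lemma}
\proof
The class $\si_{\{y\}}$ is locally constant as $y$ varies in an open $n$-cell, so such a cell
is either contained in $S$ or disjoint from it. A small ball about any $x\in X$ is a cone
over the link of $x$ \cite[I.7.39]{BH99}, and the link is a complex of dimension at most
$n-1$. Hence $H_n(X,X\setminus\{x\})$ is the group of cellular $(n-1)$-cycles of the link.
The coefficients of $\si_{\{x\}}$ are, up to sign, the values $\si_{\{y\}}$ on the $n$-cells
containing $x$. So each point of $S$ lies in a closed $n$-cell contained in $S$.

Straight segments in an open $n$-cell are local geodesics in $X$, and hence geodesics.
Therefore closed $n$-cells are flat polyhedra. This completes the proof when $X$ is locally
finite.

Suppose now that there are finitely many isometry types of cells. After subdividing, we may
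assume that $X$ is simplicial. The simplices have bounded diameter, and each $n$-simplex
contains a ball of a fixed positive radius in its interior. By (T2), each ball $B_S(x,r)$
meets a number of $n$-simplices of $S$ which is bounded in terms of $r$. In particular $S$ is
locally polyhedral.

Let $K$ be the union of these simplices. We must show that, for fixed $r$, there are only
finitely many possibilities for the isometry type of $K$ in the metric of $X$. By a theorem
of Bridson \cite[I.7.28--I.7.30]{BH99}, a geodesic of bounded length lies in a union of a
bounded number of simplices. So there is an $m=m(r)$ with the following property. For any
simplices $e,e'\subset K$, the distance function on $e\times e'$ is the minimum of the path
metrics $d_W$, where $W$ ranges over the connected subcomplexes of $X$ which contain
$e\cup e'$ and have at most $m$ simplices.

Identify each simplex with one of finitely many models. Up to isomorphism there are finitely
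many triples $(W,e,e')$, and so finitely many functions $d_W|_{e\times e'}$. There are then
only finitely many minima of such functions. Since $K$ has a bounded number of simplices,
(T3) follows.
\qed

\bigskip
{\em Proof of Theorem \ref{main}.}
Lemma \ref{lemsupport} bounds the Hausdorff distance between $S$ and $Q$, and gives (T1) and
(T2). Property (T3) holds by Lemma \ref{lemcocompact} in case (a), and by Lemma
\ref{lemcomplex} in case (b). Parts 1 and 2 now follow from Theorem \ref{thmqflat}. Part 3
follows from Lemma \ref{lemcomplex} and the second assertion of Theorem \ref{thmtame}.
\qed

\end{document}
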